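\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\ord}{ord}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
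\newcommand{\eps}{\varepsilon}
\newcommand{\dbl}{[\![}
\newcommand{\dbr}{]\!]}
\newcommand{\dpl}{(\!(}
\newcommand{\dpr}{)\!)}

\begin{document}

\title{Irreducibility of quadratic dynatomic curves\\ in characteristic at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The dynatomic curves parametrize the polynomials $Z^2+c$ together with a point of given preperiod and period. They are known to be irreducible in characteristic zero. We prove that all of them are geometrically irreducible in every characteristic $p\ge5$. No condition relates $p$ to the period or the preperiod, and the curves may be singular. The proof classifies the leading terms of rational functions whose divisor lies on the Julia set at $c=\infty$. For primes such as those of Mersenne and Fermat the Frobenius produces additional leading terms. We determine these and show that they do not arise from factors of dynatomic polynomials.

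\noindent
{\it Mathematics Subject Classification (2020)\/}: 37P45, (11G20, 14G17, 37P05, 37P20)
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

As dynamical counterparts of the modular curves $Y_1(n)$, Bousch \cite{Bousch} and Morton \cite{Morton} studied the curves which classify a quadratic polynomial with a periodic point. This article is about their irreducible components in positive characteristic. Let $f(Z)=Z^2+c$ and let $f^n$ be its $n$-th iterate.

\begin{definition}
For $m,n\ge1$ the \emph{dynatomic polynomials} in $\BZ[c,Z]$ are
\[
\Phi_{0,n}:=\prod_{l\mid n}\bigl(f^l(Z)-Z\bigr)^{\mu(n/l)}\qquad\text{and}\qquad
\Phi_{m,n}:=\frac{\Phi_{0,n}\circ f^m}{\Phi_{0,n}\circ f^{m-1}}\,.
\]
Their zero loci are the \emph{dynatomic curves} $Y_1(n)$ and $Y_1(m,n)$. The quotient of $Y_1(n)$ by $f$ is denoted $Y_0(n)$.
\end{definition}

In characteristic zero these curves are geometrically irreducible; see \cite{Bousch,LS,Morton,BuffTan,Gao}. Morton \cite{Morton} proved that $Y_1(n)$ remains so modulo the odd primes which do not divide a certain discriminant depending on $n$. Doyle, Krieger, Obus, Pries, Rubinstein-Salzedo and West \cite[Theorems~B and D]{DKOPRW} treated in addition the odd primes $p\nmid n$ which divide the primitive factor of this discriminant exactly once. These results leave many primes undecided, and the curves do acquire singularities. For example, $Y_1(5)$ is singular modulo $5$ and $3701$, and for $n>3$ the curve $Y_1(n)$ is singular modulo every odd prime dividing $n$; see \cite{DKOPRW}. Doyle and Poonen \cite{DP} showed that the degrees and gonalities of the components tend to infinity. In \cite[\S\,2]{DP} they record the expectation, supported by computations, that irreducibility holds in all odd characteristics. Our main result confirms this for every odd prime other than $3$.

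\bigskip\noindent
{\bfseries Theorem~\ref{ThmMain}.}
{\itshape Let $p\ge5$ be a prime. Then $\Phi_{m,n}$ is irreducible in $\overline\BF_p[c,Z]$ for all $m\ge0$ and $n\ge1$.}

\bigskip

Two steps of our proof fail for $p=3$; see Remark~\ref{RemThree}. So we leave open the following

\begin{question}
Does Theorem~\ref{ThmMain} hold for $p=3$?
\end{question}

Let us describe the proof. Put $c=-s^2$. All preperiodic points of $f$ lie in a Cantor set $J\subset\BF_p\dpl1/s\dpr$, which we review in Section~\ref{SectJulia}. To a factor $P$ of $\Phi_{m,n}$ we attach the function $\pm P(Z)/P(-Z)$. Its divisor lies on $J$, and its expansion at $Z=\infty$ has coefficients in $\BF_p[c]$. The obvious functions with these properties are
\[
T_l:=\frac{f^l(Z)+Z}{f^l(Z)-Z}\qquad\text{for }l\ge1\,,
\]
and they account for all others in the following sense.

\bigskip\noindent
{\bfseries Corollary~\ref{CorApprox}.}
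{\itshape Let $F$ be a quotient of monic polynomials of the same degree in $\BF_p[c][Z]$ with all zeros in $J$, and assume $F(-Z)=F(Z)^{-1}$. Then for every $N$ there is a finite product $T$ of integer powers of the $T_l$ with $F/T=1+O(Z^{-N})$.}

\bigskip

In Sections~\ref{SectUnits} and \ref{SectSpecial} we find the monomials $s^kZ^{-b}$ with $k\ge0$ which can be the leading term of $U-1$ for a function $U$ with divisor on $J$. For most primes this immediately gives the corollary. The exceptions are the primes of the form $p=(2^h-1)/(2^{h'}-1)$, which we call \emph{resonant}. They include $5,7,17,31,73$ and $127$. For them the leading terms of $T_h$ and $T_{h'}^p$ cancel, and this creates infinitely many further leading terms. The exponential equations solved in Section~\ref{SectDioph} allow us to list these, and in Section~\ref{SectIntegral} we exclude each of them by computing a term of higher order. In Section~\ref{SectIrred} we deduce the theorem.

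The method of examining the first nontrivial coefficient of the quotient of a polynomial by its reflection goes back to Smyth's work \cite{Smyth} on Lehmer's problem. The factorization of invertible functions on an annulus used in Lemma~\ref{LemmaBranch} is standard in rigid analysis; see \cite[Chapter~2]{FvdP}.

\subsection*{Notation}
We use the following symbols.
\begin{tabbing}
$\psi_\pm(Z):=\pm sr$\hspace{3.1cm}\=\kill
$p$\> a prime with $p\ge5$,\\[1mm]
$q$\> a variable power of $p$, where $q=1$ is allowed,\\[1mm]
$v_\ell$\> the $\ell$-adic valuation on $\BZ$,\\[1mm]
$K:=\BF_p\dpl1/s\dpr$\> with $\deg s=1$, $|s|>1$ and $c=-s^2$,\\[1mm]
$[k,b]:=s^kZ^{-b}$\> a monomial,\\[1mm]
$u:=Z/s$, \ $w:=Z/s^2$\> two rescaled coordinates,\\[1mm]
$r:=(1+w)^{1/2}$\> the binomial series in $\BF_p\dbl w\dbr$,\\[1mm]
$\psi_\pm(Z):=\pm sr$\> the two inverse branches of $f$,\\[1mm]
$L(V):=(V-1)/(V+1)$\> the Cayley transform.
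\end{tabbing}
Whenever we speak of $k$ and $b$ for a monomial, we mean its exponents in the notation $[k,b]$. We will use the identities
\begin{equation}\label{EqCayley}
L(V^{-1})=-L(V)\,,\qquad L(V^p)=L(V)^p\,,\qquad L(VV')=\frac{L(V)+L(V')}{1+L(V)L(V')}\,.
\end{equation}

\section{Review of the Julia set at infinity}\label{SectJulia}

We recall the symbolic dynamics from \cite[Lemma~1]{Morton} and \cite[Lemma~4.2]{DP}. The branch $\psi_\pm$ maps $s\BF_p\dbl1/s\dbr$ into $\pm s+\BF_p\dbl1/s\dbr$. It lowers the degree of differences by exactly one, because $\psi_\pm(\xi)-\psi_\pm(\xi')=(\xi-\xi')/(\psi_\pm(\xi)+\psi_\pm(\xi'))$. So for every sequence of signs $(e_i)_{i\ge0}$ there is a unique $\xi\in K$ with $f^i(\xi)\in e_is+\BF_p\dbl1/s\dbr$ for all $i$. We write $e_i=e_i(\xi)$ and let $J$ be the set of these points. If the sequences of $\xi$ and $\xi'$ first differ at the index $i$, then $\deg(\xi-\xi')=1-i$. A \emph{cylinder of length $l$} is a subset of $J$ defined by fixing $e_0,\ldots,e_{l-1}$.

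On $J$ the map $f$ acts as the shift, the map $\xi\mapsto-\xi$ changes only $e_0$, and the automorphism $s\mapsto-s$ of $K$ changes all $e_i$. The set
\[
J_{m,n}:=\{\,\xi\in J\colon e_{i+n}(\xi)=e_i(\xi)\text{ for all }i\ge m\,\}
\]
consists of $2^{m+n}$ zeros of $f^{m+n}-f^m$, hence of all of them. Therefore $\Phi_{m,n}$ is separable, and its zeros are the points of $J$ with exact preperiod $m$ and exact period $n$.

For $S=\sum_{i\in I}t^i\in\BF_2[t]$ we set $\chi_S:=\prod_{i\in I}e_i$. The restriction of $\chi_S$ to $J_{m,n}$ depends only on $S$ modulo $t^m(t^n+1)$. These restrictions form a basis of the space of functions $J_{m,n}\to\BF_p$.

\section{Resonant primes}\label{SectDioph}

\begin{definition}
The prime $p$ is \emph{resonant} if $(2^h-1)/(2^{h'}-1)$ is a power of $p$ for some integers $h>h'\ge1$. In this case we set $\alpha:=2^h+1$ and $\beta:=2^{h+1}+1$.
\end{definition}

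In this section $p$ is resonant. We need two published results. By Zsigmondy's theorem \cite{Zsig}, for every positive integer $a\ne1,6$ there is a prime modulo which $2$ has order $a$. By Bugeaud, Mignotte and Roy \cite{BMR}, if $(x^n-1)/(x-1)=y^\ell$ with integers $x,y>1$, $n>2$ and a prime $\ell$, then either $(x,y,n,\ell)=(18,7,3,3)$, or $x$ has a prime factor congruent to $1$ modulo $\ell$.

\begin{lemma}\label{LemmaRes}
The integer $h$ is the order of $2$ modulo $p$. It is a power of a prime $\rho$, we have $h'=h/\rho$, and $p=(2^h-1)/(2^{h'}-1)$.
\end{lemma}

\begin{proof}
We have $h'\mid h$, and $h\ne6$ because $63$, $21$ and $9$ are not powers of $p$. Zsigmondy's theorem gives the first assertion. For a proper divisor $d$ of $h$ the number $2^d-1$ is prime to $p$, hence divides $2^{h'}-1$, and so $d\mid h'$. This gives the second assertion. Write $(2^h-1)/(2^{h'}-1)=p^e$. If $\rho$ is odd then $e=1$ by \cite{BMR}. If $\rho=2$ then $p^e-1=2^{h'}$. An odd $e>1$ would give the odd factor $(p^e-1)/(p-1)$ of $2^{h'}$. For even $e$ both $p^{e/2}\pm1$ would be powers of $2$, forcing $p=3$.
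\end{proof}

In particular $h\ge3$ and $v_2(p-1)=h'$. If $h$ is odd, then $p\equiv1\bmod3$, and $3$ divides $\alpha$ but not $\beta$. If $h$ is even, then $h'$ is even and $3\mid\beta$.

\begin{proposition}\label{PropDioph}
Let $j,l,e\ge1$ and $b,b'\in\{1,\alpha,\beta\}$ satisfy
\begin{equation}\label{EqDioph}
2^jb-1=p^e(2^lb'-1)\,.
\end{equation}
Then $b=b'=1$ and $(j,l,e)=(h,h',1)$.
\end{proposition}

\begin{proof}
The equation can be written as $2^lb'p^e-2^jb=p^e-1$. So
\begin{equation}\label{EqTwoAdic}
\min\{j,l\}=v_2(p^e-1)\quad\text{if }j\ne l\,,\qquad\text{and}\qquad j<v_2(p^e-1)\quad\text{if }j=l\,.
\end{equation}

\noindent
1. \emph{It is impossible that $b=b'>1$ while $e$ and $j-l$ are even.} Otherwise $x=2^{(j-l)/2}$ would be even and would solve $Mx^2-(M-1)y^2=1$ with $M=2^lb$ and $y=p^{e/2}$. But a positive solution with $x>1$ has $y>x$, and yields the solution $x'=(2M-1)x-2(M-1)y$, $y'=|(2M-1)y-2Mx|$ with $0<x'<x$ and $x'\equiv x\bmod2$. By descent $x$ is odd.

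For $b=b'$ we also have $2^lb(2^{j-l}-1)=(p^e-1)(2^lb-1)$. Hence $j-l$ is even as soon as there is an odd prime $\ell$ with $v_\ell(p^e-1)>v_\ell(b)$ modulo which $2$ has even order. We call such an $\ell$ a \emph{witness}.

\medskip\noindent
2. \emph{The case $b=1$.} If $b'=1$ we use Lemma~\ref{LemmaRes}. Let $b'>1$. Then $j>l=v_2(p^e-1)$. Moreover $h\mid j$ and $e\le v_p(2^j-1)=1+v_p(j/h)$. Since $2^j\le p^e2^l\beta<2^{(2e+2)h}$, we obtain $p^{e-1}\le j/h\le2e+1$. So either $e=1$, or $(p,e,j,l)=(5,2,20,3)$, and in the latter case the left side of \eqref{EqDioph} is too large. If $e=1$ then $l=h'$, and $2^{h'}-1$ divides $2^{h'}b'-1$, which is congruent to $1$ or $2$ modulo $2^{h'}-1$. Thus $h'=l=1$. Now $2^j=(2^h-1)(2b'-1)+1\equiv2^h\bmod2^{h+1}$ gives $j=h$, which is too small.

\medskip\noindent
3. \emph{The case $b=\beta$.} Here $3\cdot2^j\equiv1\bmod p$, whence $2^j\cdot3(2^{h'}-1)\equiv2^{h'}-1\bmod2^h-1$. So the binary word of length $h$ for $3(2^{h'}-1)$ is a cyclic shift of a block of $h'$ ones. Up to leading zeros this word is $11$ for $h'=1$, and $10\,1^{h'-2}\,01$ for $h'\ge2$. It follows that $h'=2$, so $p=5$, $\alpha=17$, $\beta=33$, and $j$ is odd.

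Suppose $b'\ne33$. Reduction modulo $3$ shows that $e$ is odd and $2^lb'\equiv2\bmod3$. In particular $v_2(5^e-1)=2$. If $b'=1$ then $l$ is odd, and \eqref{EqTwoAdic} gives $j=l=1$ and $65=5^e$, which is false. If $b'=17$ then $l$ is even, so $l=2$ and $-1\equiv67\cdot5^e\equiv5^e\bmod11$. This is false because $5$ has order $5$ modulo $11$.

So $b'=33$. Reduction modulo $33$ shows $10\mid e$. The prime $521$ divides $5^5+1$. It is a witness, because $520=8\cdot65$ and $2^{65}\equiv286\bmod521$. This contradicts step~1.

\medskip\noindent
4. \emph{The case $b=\alpha\ne b'$.} For $b=\alpha$ reduction modulo $p$ gives $j\equiv-1\bmod h$. Hence $2^h-1$ divides both sides of \eqref{EqDioph}, and $2^{h'}-1$ divides $2^lb'-1$. Reduction modulo $3$ now excludes $b'=\beta$, and for $b'=1$ it shows that $h=2h'$. In the latter case $h'\mid l$. Also $l\mid h$, because $2^{j+h}+2^j\equiv1\bmod2^l-1$. Therefore $2^j\alpha-1=(2^h-1)p^a$ with $a\ge0$. Modulo $\alpha$ we have $2p^a\equiv1$ and $p^2\equiv2^{h'+1}$, and $2$ has order $4h'$. Thus $4h'$ divides $2+(h'+1)a$, and $a\equiv2\bmod4$. Then $j>h$ and so $p^a\equiv1\bmod2^h$. This contradicts $v_2(p^a-1)=h'+1<h$.

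\medskip\noindent
5. \emph{The case $b=b'=\alpha$.} As in step~4 we have $j\equiv-1\bmod h$ and $l\equiv-1\bmod h'$. Also $j>l=v_2(p^e-1)$ and $p^e\equiv1\bmod\alpha$. If $e$ is odd then $l=h'$, so $h'=l=1$. Reduction modulo $2^{h+1}$ then gives $j=h$, a contradiction. So $e$ is even, and by step~1 it suffices to show that $j-l$ is even. If $h$ is even, then $j$ and $l$ are both odd. For odd $h$ we exhibit a witness.

Let $\rho\ge5$ and $p\ne127$. A prime modulo which $2$ has the even order $h-h'$ divides $p-1=2^{h'}(2^{h-h'}-1)/(2^{h'}-1)$. It does not divide $\alpha$, since $h-h'\nmid2h$. For $p=127$ the prime $3$ is a witness. For $p=7$ we have $\alpha=9$, so $3\mid e$, and the divisor $19$ of $7^3-1$ is a witness. Finally let $\rho=3$ and $3\mid h'$. A prime modulo which $2$ has order $6h'$ divides the factor $4^{h'}-2^{h'}+1$ of $\alpha$, and $p\equiv2^{h'+1}$ modulo this prime. Hence $6h'\mid e(h'+1)$ and $9\mid e$. Then $v_3(p^e-1)\ge v_3(2^{h'}+1)+2=v_3(\alpha)+1$, and $3$ is a witness.
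\end{proof}

\begin{lemma}\label{LemmaDioph}
Let $p^e(2^a+1)=2^jb-1$ with $e\ge0$, $j\ge1$ and $b\in\{1,\alpha,\beta\}$. Assume one of the following:
\begin{enumerate}
\item $a\in\{h+1,2h,2h+1\}$,
\item $a=h$, and $e=0$ or $h'>1$,
\item $a=3$ and $p=5$.
\end{enumerate}
Then $a=h+1$ and $b=\alpha$. In particular, cases (b) and (c) do not occur.
\end{lemma}

\begin{proof}
If $p^e\equiv1\bmod4$ then $j=1$. So the right side is $1$, $2^{h+1}+1$ or $2^{h+2}+1$, and the claim follows by inspection. Otherwise $p=2^h-1$, the exponent $e$ is odd, and $a>h$. From $v_2(p^e+1)=h$ we get $j=h$. Then $b\equiv1\bmod p$, so $b=1$ and the right side is too small.
\end{proof}

\section{Units}\label{SectUnits}

From now on $p\ge5$ is arbitrary again. Statements involving $h$, $\alpha$ or $\beta$ concern only resonant $p$.

The \emph{inner size} and the \emph{outer size} of a monomial $M=[k,b]$ are
\[
\inn M:=b-k\qquad\text{and}\qquad\out M:=2b-k\,.
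\]
They measure $M$ on the circles $|Z|=|s|$ and $|Z|=|s|^2$, and $M=w^{\inn M}(s/Z)^{\out M}$. The ring $\CS:=\BF_p\dbl w,s/Z\dbr$ consists of Laurent series which converge between these circles. It has the subrings $\CR:=\BF_p\dbl1/s,s/Z\dbr$ and $\CR':=\BF_p\dbl1/s,w\dbr$, whose monomials are those of $\CS$ with $b\ge0$ and $b\le0$, respectively.

\begin{definition}
Let $\CU_0\subset\CR^\times$ be the group of finite products $\prod_{\xi\in J}(Z-\xi)^{n_\xi}$ with $\sum n_\xi=0$, and let $\CU$ be its $s^{-1}$-adic closure in $\CR$. We call the elements of $\CU$ \emph{units}. A unit $U$ is \emph{pure of type $M$} if $U-1\in M\CR^\times$.
\end{definition}

All monomials of $U-1$ and of $L(U)$ have $b\ge1$. For $U\ne1$ the \emph{inner monomial} of $U$ is the monomial of $U-1$ with least inner size and, among these, with least $b$.

Suppose that all monomials of $U-1$ have inner size at least $\sigma$. We write the sum of the terms of inner size $\sigma$ as $s^{-\sigma}g(u)$ and call $g$ the \emph{inner form} of $U$ of size $\sigma$. Since $(Z-\xi)/s$ is invertible in $\BF_p[u,(u^2-1)^{-1}]\dbl1/s\dbr$, the function $g$ is rational, has poles at most at $\pm1$, and vanishes at $\infty$. For $\sigma=0$ we have $1+g=\bigl(\frac{u+1}{u-1}\bigr)^a$ with $a\in\BZ$. If $U\in\CU_0$, then $a=0$ if and only if the divisor of $U$ has degree zero on both cylinders of length one. For $\sigma\ge1$ the inner forms of size $\sigma$ make up an $\BF_p$-vector space $G_\sigma$. Using the outer size instead, we obtain in the same way the space $W_\sigma\subset w^{-1}\BF_p[w^{-1}]$ of \emph{outer forms}. Here $s^{-\sigma}w^{-b}=[2b-\sigma,b]$. All these forms are attained on $\CU_0$.

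\begin{lemma}\label{LemmaBranch}
\begin{enumerate}
\item Let the divisor of $U\in\CU_0$ have degree zero on both cylinders of length one. Then $U\circ\psi_\pm=U_\pm A_\pm$ with $U_\pm\in\CU_0$ and $A_\pm\in1+s^{-1}\CR'$. The divisor of $U_\pm$ is the image under $f$ of the part of the divisor of $U$ on which $e_0=\pm1$.
\item Let $\sigma\ge1$, and let $g\in\BF_p(u)$ vanish at $\infty$ and have poles at most at $\pm1$. Then $g\in G_\sigma$ if and only if the polar parts of $g(r)$ and $g(-r)$ in $\BF_p\dpl w\dpr$ both lie in $W_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $e_0(\xi)=\mp1$ then $\psi_\pm-\xi\in s\CR'^\times$. If $e_0(\xi)=\pm1$ then $\psi_\pm-\xi=(Z-f(\xi))/(\psi_\pm+\xi)$, and the denominator lies in $s\CR'^\times$. This gives the factorization with $A_\pm\in\CR'^\times$. Composition with $\psi_\pm$ is the substitution $u\mapsto\pm r$ with values in $\BF_p\dpl w\dpr\dbl1/s\dbr$. In this ring $U_\pm\equiv1\bmod s^{-1}$, and $U_\pm-1$ involves only negative powers of $w$, while $A_\pm$ involves none. So if $U$ has the inner form $g$ of size $\sigma\ge1$, then $U_\pm\equiv A_\pm\equiv1\bmod s^{-\sigma}$, and the outer form of $U_\pm$ of size $\sigma$ is the polar part of $g(\pm r)$. This proves (a) and one direction of (b). For the converse note that every pair $(U_+,U_-)$ comes from some $U$, and that an inner form is determined by its two polar parts.
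\end{proof}

\begin{example}\label{ExPure}
(a) For $\xi\ne\xi'$ in $J$ the unit $(Z-\xi)/(Z-\xi')$ is pure of type $[\deg(\xi-\xi'),1]$. If $U$ is pure of type $[k,b]$, then $U\circ f$ is pure of type $[k,2b]$. Moreover, $U^a$ is pure of type $[qk,qb]$, where $q$ is the largest power of $p$ dividing $a\ne0$.

\smallskip\noindent
(b) The function $T_j$ lies in $\CU_0$, and $L(T_j)=Z/y$ for $y:=f^j(Z)$. Let $N:=2^j\equiv1\bmod p$. The quotient $y/Z^N$ is a polynomial in $u^{-2}$ and $Z^{-2}$, and all its non-constant terms are divisible by $u^{-2}$. Its part of inner size zero is $(1-u^{-2})^{N/2}$, and the coefficient of $s^2Z^{-4}$ is $-N/4$. Therefore
\begin{equation}\label{EqTheta}
L(T_j)-Z^{1-N}=\frac{s^2\,\Theta}{2y}\qquad\text{with}\qquad\Theta\in Z^{-1}\BF_p\dbl u^{-2},Z^{-2}\dbr\,,
\end{equation}
and the coefficients $\Theta_{k,b}$ of $[k,b]$ in $\Theta$ satisfy
\begin{equation}\label{EqThetaCoeff}
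\Theta_{0,1}=1\,,\qquad\Theta_{0,3}=\tfrac12\,,\qquad\Theta_{2,3}=\tfrac14\,,\qquad\Theta_{4,5}=\tfrac18\,.
\end{equation}

\noindent
(c) Let $p$ be resonant and $E:=T_h/T_{h'}^p$. We have $L(T_{h'})^p\in Z^{1-2^h}(1+u^{-2p}\BF_p\dbl u^{-2},Z^{-2}\dbr)$. By \eqref{EqCayley} and (b) it follows that $L(E)=s^2\Theta/(2f^h(Z))$ for a series $\Theta\in Z^{-1}\BF_p\dbl u^{-2},Z^{-2}\dbr$ which again satisfies \eqref{EqThetaCoeff}. In particular $E$ is pure of type $[2,\alpha]$.
\end{example}

\begin{lemma}\label{LemmaExist}
\begin{enumerate}
\item If $j\ge0$, $1\le b\le2^j$ and $b-k\ge2^j-1$, there is a pure unit of type $[k,b]$. In particular $w^{-b}\in W_{2b-k}$.
\item If $j\ge1$, $\sigma\ge2^j-1$ and $0\le l<2^j$, then $u^l/(u^2-1)^{2^{j-1}}\in G_\sigma$.
\item If $p$ is resonant, there is a pure unit $E'$ of type $[1,\beta]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with an observation. Let $U$ have the inner monomial $[k,b]$. Assume that every $[k',b']$ with $1\le b'<b$ and larger inner size is the type of a pure unit. We order these monomials by inner size and then by $b'$, and remove them one after the other by multiplying $U$ with powers of the pure units. The product converges to a pure unit of type $[k,b]$.

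For $j=0$ assertion (a) is Example~\ref{ExPure}(a). By Lemma~\ref{LemmaBranch}, assertion (a) for $j-1$ implies (b) for $j$. By (b) every monomial in (a) is an inner monomial, and (a) for $j$ follows from the observation by induction on $b$.

To prove (c) let $\sigma=2^{h+1}$. The space $W_\sigma$ contains $w^{-\alpha}$ by Example~\ref{ExPure}(c), and it contains $w^{-b}$ for $1\le b\le2^h$ by (a). So $u/(u^2-1)^\alpha\in G_\sigma$, and $[1,\beta]$ is an inner monomial. The observation applies by (a) with $j=h+1$.
\end{proof}

\begin{remark}\label{RemSym}
We call a unit $U$ \emph{symmetric} if the parities of $k$ and of $b$ are constant on the monomials of $L(U)$. The group of order four generated by $Z\mapsto-Z$ and $s\mapsto-s$ acts on $\CU$. For a character $\chi$ of this group, the unit $\prod_\gamma\gamma(U)^{\chi(\gamma)}$ is symmetric. Since $4$ is invertible in $\BF_p$, it follows that the even and the odd part of any $g\in G_\sigma$ are inner forms of symmetric units. In the same way we may and do choose $E'$ symmetric.
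\end{remark}

\section{Special monomials}\label{SectSpecial}

\begin{definition}
A monomial is \emph{special} if it equals $[qk,q2^ib]$, where $i\ge0$, and where $[k,b]$ is one of
\[
[1,1]\,,\quad[0,2^l-1]\,,\qquad\text{or, if $p$ is resonant,}\qquad[2,\alpha]\,,\quad[1,\beta]\,,\quad[0,2^l\beta-1]
\]
with $l\ge1$.
\end{definition}

By Example~\ref{ExPure} and Lemma~\ref{LemmaExist}(c), every special monomial with $k>0$ is the type of a pure unit. The outer sizes of the five families are
\begin{equation}\label{EqSizes}
q(2^{i+1}-1)\,,\quad2^{i+1}q(2^l-1)\,,\quad2q(2^i\alpha-1)\,,\quad q(2^{i+1}\beta-1)\,,\quad2^{i+1}q(2^l\beta-1)\,.
\end{equation}
For $\sigma\ge1$ let $\Gamma_\sigma$ be the space of finite sums $\gamma=\sum_{b>\sigma/2}c_bw^{-b}$ such that all monomials of $s^{-\sigma}r\gamma$ with $k\ge0$ are special. We set $\gamma_{q,b}:=(1+w)^{(q-1)/2}w^{-qb}$.

\begin{lemma}\label{LemmaGamma}
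\begin{enumerate}
\item Let $\sigma$ be odd. The special monomials of outer size $\sigma$ have the form $[q,qb]$ with $b\in\{2^i,2^i\beta\}$, and the corresponding $\gamma_{q,b}$ form a basis of $\Gamma_\sigma$. There is at most one such monomial, unless $p$ is resonant and $\sigma=q(2^h-1)$. In that case there are two, namely $[q,q2^{h-1}]$ and $[pq,pq2^{h'-1}]$.
\item Let $\sigma$ be even. Then $\Gamma_\sigma=0$, unless $p$ is resonant and $\sigma=q2^{h+1}$. In that case $\Gamma_\sigma=\BF_p\gamma_{q,\alpha}$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element $\gamma\in\Gamma_\sigma$ is determined by the terms of $s^{-\sigma}r\gamma$ with $k>0$, and
\[
r\gamma_{q,b}=w^{-qb}\bigl(1+\tfrac12w^q+O(w^{2q})\bigr)\,.
\]
This gives the basis in (a). The count follows from \eqref{EqSizes} and Proposition~\ref{PropDioph} if $p$ is resonant, and from the definition of resonance if it is not.

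In (b) the same proposition shows that at most one special monomial of outer size $\sigma$ has $k>0$. If there is none then $\Gamma_\sigma=0$. Otherwise it is $[2q,q2^i\alpha]$, and $\Gamma_\sigma\subset\BF_p\gamma_{q,2^i\alpha}$. Equality holds if and only if $[0,q(2^i\alpha-1)]$ is special. This is so for $i=0$, and by Proposition~\ref{PropDioph} it is not so for $i\ge1$.
\end{proof}

We can now prove our classification of leading terms.

\begin{theorem}\label{ThmSpecial}
Let $U\ne1$ be a unit.
\begin{enumerate}
\item If the inner monomial of $U$ has $k\ge0$, then it is special.
\item Let $\sigma\ge1$. Assume that the monomials of $U-1$ with $k\ge0$ have outer size at least $\sigma$, and that those with $k<0$ have inner size greater than $\sigma/2$. Then all monomials of $U-1$ with $k\ge0$ and outer size $\sigma$ are special.
\end{enumerate}
\end{theorem}

\begin{proof}
An inner monomial of inner size zero equals $[q,q]$ and is special. We proceed by induction on $\sigma$. Note that $k\ge0$ is equivalent to $\inn M\le\frac12\out M$.

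\medskip\noindent
1. \emph{Assertion (a) for inner sizes at most $\sigma/2$ implies (b) for $\sigma$.} Suppose that $U-1$ contains a non-special monomial $M$ with $k\ge0$ and $\out M=\sigma$. Let $M'=[k',b']$ be the inner monomial of $U$. Then $\inn M'\le\inn M\le\sigma/2$. So $k'\ge0$ and $\out M'\ge\sigma$, and $M'$ is special. If $k'=0$, all three inequalities between sizes are equalities and $M'=M$, which is impossible. Hence $k'>0$.

We multiply $U$ by a pure unit of type $M'$ which removes $M'$. If $\inn M'=0$, we take for this a power of $(Z+\xi)/(Z-\xi)$ which removes the entire inner form. The only other coefficients that change belong to proper multiples of $M'$ in $\CR$, and these have outer size greater than $\sigma$. Thus the hypothesis of (b) and the coefficient of $M$ are preserved, while the inner monomial advances strictly. This can be repeated indefinitely. But only finitely many special monomials have inner size between $1$ and $\sigma/2$, a contradiction.

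\medskip\noindent
2. \emph{Assertion (b) for $\sigma$ implies (a) for inner size $\sigma$.} The inner form $g$ vanishes at $\infty$ to order at least $\sigma$. By Remark~\ref{RemSym} we may assume that $g$ is even or odd. Then $g=u^e\gamma(u^2-1)$ with $e\in\{0,1\}$, where $\gamma(w)$ is a linear combination of the $w^{-b}$ with $2b-e\ge\sigma$. By Lemma~\ref{LemmaBranch}(b) and by assertion (b), all monomials of $s^{-\sigma}r^e\gamma(w)$ with $k\ge0$ are special.

If $e=0$, the inner monomial is $[k,2b]$ for a special monomial $[k,b]$, and so it is special. If $e=1$ then $\gamma\in\Gamma_\sigma$, and we apply Lemma~\ref{LemmaGamma}. The element $\gamma_{q,b}$ corresponds to $g=\bigl(u/(u^2-1)^b\bigr)^q$. For even $\sigma$ this gives the inner monomial $[q,q\beta]$. For odd $\sigma$ with $\dim\Gamma_\sigma=1$ it gives $[0,q(2b-1)]$, which is special. In the remaining case $g$ is the $q$-th power of
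\[
c_1\frac{u}{(u^2-1)^{2^{h-1}}}+c_2\Bigl(\frac{u}{(u^2-1)^{2^{h'-1}}}\Bigr)^p=u^{1-2^h}\bigl(c_1+c_2+2^{h-1}c_1u^{-2}+\ldots\bigr)
\]
with $(c_1,c_2)\ne(0,0)$. So the inner monomial is $[0,q(2^h-1)]$ or $[2q,q\alpha]$.
\end{proof}

\section{Integral units}\label{SectIntegral}

To exploit Theorem~\ref{ThmSpecial}(b) we give a monomial $M$ of $\CS$ the \emph{weight}
\[
\wt M:=\min\bigl\{\out M,\ \max\{\inn M,\tfrac12\out M\}\bigr\}=
\begin{cases}\tfrac12\out M&\text{if }k\ge0,\\ \min\{\inn M,\out M\}&\text{if }k<0.\end{cases}
\]
Multiplication by a monomial of $\CS$ does not lower the weight, and multiplication by $1/s$ raises it. If $b\ge0$ then $\wt M\ge\inn M$. A product of $a$ monomials of weight at least $\nu$ has weight at least $(a+1)\nu/2$. Indeed, if one factor has $k\ge0$, the product has outer size at least $(a+1)\nu$, and otherwise both of its sizes are at least $a\nu$.

We work in $\CS[\eps]=\CS\times\CS$ with $\eps^2=1$. We call $A$ and $B$ the \emph{first} and the \emph{second component} of $A+\eps B$. The weight of an element is the least weight of its monomials. For $V$ with $\wt(V-1)>0$, we refer to $\wt L(V)$ as the \emph{order} of $V$, and to the part of $L(V)$ of this weight as the \emph{leading form} of $V$. The order of $1$ is $\infty$. If $V$ and $V'$ have order at least $\nu$, then by \eqref{EqCayley}
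\begin{equation}\label{EqAdd}
L(VV')\equiv L(V)+L(V')\quad\text{modulo terms of weight}\ge2\nu\,.
\end{equation}
We set
\[
x_1:=\eps sr\qquad\text{and}\qquad x_0:=s(1+\eps r/s)^{1/2}=s+\tfrac12\eps r-\tfrac18r^2s^{-1}+\ldots\,,
\]
so that $f(x_0)=x_1$ and $f(x_1)=Z$. A series is \emph{integral} if $k$ is even and non-negative for all its monomials.

\begin{definition}
Let $\CV$ be the group of those $V$ whose values at $\eps=1$ and at $\eps=-1$ lie in $\CU\cdot(1+s^{-1}\CR')$. Let $\CI$ be the set of those $I$ with $L(I)=x_0(x_1B+B')$ for integral series $B\in s^{-2}\CS$ and $B'\in s^{-1}\CS$.
\end{definition}

The set $\CI$ is a group by \eqref{EqCayley}, because $x_0^2=x_1+s^2$ and $x_1^2=Z+s^2$, and because $x_0/s$ and $x_1/s$ are invertible in $\CS[\eps]$. A unit $U$ gives the two elements $U=(U,U)$ and $U^\eps:=(U,U^{-1})$ of $\CV$, and $L(U^\eps)=\eps L(U)$. The two groups are related to our problem by the following

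\begin{lemma}\label{LemmaGlobal}
Let $F\in\CU_0$ be a quotient of monic polynomials in $\BF_p[c][Z]$ with $F(-Z)=F(Z)^{-1}$, whose divisor has degree zero on all cylinders of length two. Then $F(x_0)\in\CI\cap\CV$. If $F(x_0)$ has order at least $\nu\in\BZ$, then $F(x)=1+O(x^{3-4\nu})$ at $x=\infty$.
\end{lemma}

\begin{proof}
Two applications of Lemma~\ref{LemmaBranch}(a) show that $F(x_0)\in\CV$. For a variable $x$ put $Z=f^2(x)$. Then $\BF_p[c][x]$ is free over $\BF_p[c][Z]$ with basis $1,x,f(x),xf(x)$. Since $L(F)$ is odd, we have $L(F)(x)=x(f(x)B+B')$ with rational functions $B,B'$ of $Z$. Their expansions at $Z=\infty$ lie in $Z^{-1}\BF_p[c]\dbl1/Z\dbr$.

The function $F$ is a product of factors $1+(\xi'-\xi)/(x-\xi')$ with $\deg(\xi'-\xi)\le-1$. For $x\in\overline K$ the inequality $|f^2(x)|>|s|$ implies $|x-\xi'|>|s|^{-1}$, and hence $|F(x)-1|<1$. So $B$ and $B'$ have no poles on $|Z|>|s|$, and their Laurent expansions on $|s|<|Z|<|s|^2$ agree with those at $\infty$. This proves $F(x_0)\in\CI$. If the order is at least $\nu$, then $s^2B$ and $sB'$ have weight at least $\nu$, and so $B,B'=O(Z^{-\nu})$.
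\end{proof}

In particular $T_{i+2}(x_0)\in\CI\cap\CV$ for $i\ge0$. Its leading form is $[1,2^i]$, because $L(T_{i+2})(x_0)=x_0/f^i(Z)$.

\begin{lemma}\label{LemmaLeading}
Let $V\in\CV$ and $I\in\CI$ have order at least $\nu$, where $2\nu$ is a positive integer.
\begin{enumerate}
\item If the part of weight $\nu$ of a component of $L(V)$ contains no monomial with $k<0$, then it is a linear combination of special monomials of outer size $2\nu$.
\item If $\nu\notin\BZ$, the part of weight $\nu$ of $L(I)$ lies in the first component, and all its monomials have $k>0$. If $\nu\in\BZ$, it is the sum of the terms with $k\ge0$ of $\eps s^{-2\nu}r\gamma$, for some $\gamma=\sum_{b>\nu}c_bw^{-b}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $V=(U_+A_+,U_-A_-)$. The monomials of $L(U_\pm)$ have $b>0$, and those of $L(A_\pm)$ have $b\le0$ and $k<0$. By \eqref{EqAdd} all four factors have order at least $\nu$. Under our hypothesis the part in question is thus a non-zero scalar times the part of weight $\nu$ of $U-1$, where $U=U_+U_-^{\pm1}$. Now apply Theorem~\ref{ThmSpecial}(b) with $\sigma=2\nu$.

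\smallskip\noindent
(b) We have $L(I)=(x_0/s)(\eps rs^2B+sB')$ and $x_0/s\equiv1\bmod s^{-1}$. The monomials of $s^2B$ have $k\ge2$ and weight in $\BZ$. Those of $sB'$ have $k\ge1$ and weight in $\frac12+\BZ$. Multiplication by a power of $w$ preserves the weight of such a monomial if the result has $k\ge0$, and raises it otherwise.
\end{proof}

For resonant $p$, elements of $\CI$ and $\CV$ can share leading forms which do not come from the $T_l$. To deal with them we need a more precise computation.

\begin{lemma}\label{LemmaWindow}
Let $N=2^j\ge8$ and $y=f^j(Z)$. Let $P$ and $Q$ be integral series all of whose monomials have $k<b$. Then there are $I\in\CI$ and $V\in\CV$ of order at least $N$, and $\kappa_3\in\BF_p$, with
\[
\frac{sP+\eps s^2Q}{y}-L(I)-L(V)\equiv\frac{\eps\kappa_1Z^{-1}+\eps\kappa_2Z^{-2}+\kappa_3s^{-1}Z^{-1}}{y}
\]
modulo terms of weight $\ge N+3$, where
\begin{align*}
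\kappa_1&=\tfrac38(Q_{0,1}+Q_{2,3})-\tfrac12Q_{0,2}-\tfrac12P_{0,1}\,,\\
\kappa_2&=\tfrac38(Q_{0,2}+Q_{2,4})-\tfrac12Q_{0,3}+\tfrac3{16}Q_{2,3}-\tfrac5{16}Q_{4,5}-\tfrac12P_{0,2}\,.
\end{align*}
The order of $I$ is $N$ if $Q_{0,1}\ne0$, and it is $N+\frac12$ if $Q_{0,1}=0\ne P_{0,1}$.
\end{lemma}

\begin{proof}
Write $s/x_0=a_0-\eps ra_1/s$ with $a_0=1+\frac38r^2s^{-2}+\ldots$ and $a_1=\frac12+\frac5{16}r^2s^{-2}+\ldots$ in $\BF_p\dbl r^2s^{-2}\dbr$. Then $sP+\eps s^2Q=x_0(x_1B+B')$ for
\[
B=a_0r^{-1}Q-a_1s^{-2}P\qquad\text{and}\qquad B'=a_0P-ra_1Q\,.
\]
Decompose $B=B_++B_-$ and $B'=B'_++B'_-$ into the terms with $k\ge0$ and those with $k\le-2$. Define $I$ by $L(I)=x_0(x_1B_++B'_+)/y$. All monomials of $B$ and $B'$ have inner size at least $1$, and the coefficients of $[0,1]$ are $Q_{0,1}$ and $P_{0,1}-\frac12Q_{0,1}$. This gives the assertions on the order of $I$. Modulo terms of inner size at least $4$ we have
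\[
a_0r^{-1}\equiv1-\tfrac12w+\tfrac38w^2-\tfrac5{16}w^3+\tfrac38s^{-2}+\tfrac3{16}ws^{-2}.
\]
Hence $\kappa_1$ and $\kappa_2$ are the coefficients of $[-2,1]$ and $[-2,2]$ in $B$.

It remains to treat $C/y$ for $C:=x_0(x_1B_-+B'_-)$. All monomials of $C/y$ have outer size at least $2N$, so the terms of $C$ of inner size at least $3$ may be ignored. The other terms with $b>0$ are $\eps\kappa_1Z^{-1}+\eps\kappa_2Z^{-2}+\kappa_3s^{-1}Z^{-1}$. The other terms with $b\le0$ are a constant multiple of $\eps$ and, in either component, multiples of $s^{-a}u^l$ with $a\in\{1,2\}$ and $0\le l\le2$. We remove these by elements $U$ and $U^\eps$ of $\CV$. First choose $\xi,\xi'\in J$ with $\deg(\xi-\xi')=0$. Then
\[
L\Bigl(\frac{y-\xi}{y-\xi'}\Bigr)=\frac{\xi'-\xi}{2y-\xi-\xi'}\equiv\frac{\xi'-\xi}{2y}\,.
\]
This removes the constant, and changes only the coefficients of $s^{-1}$ and $s^{-2}$. Next, by Lemma~\ref{LemmaExist}(b) and Remark~\ref{RemSym}, there is a symmetric unit $U$ such that $L(U)$ and $s^{-a}u^l/y$ agree in inner sizes up to $N+a$. By parity their difference has inner size at least $N+a+2\ge N+3$. The lemma now follows from \eqref{EqAdd}.
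\end{proof}

\begin{definition}
A \emph{test pair of order $\nu$ and defect $\theta$} is a pair $(I,V)\in\CI\times\CV$ of elements of order $\nu$, such that $V/I$ has order $\theta>\nu$, and the second component of its leading form is a non-zero multiple of $Z^{-\theta}$. An integer $\theta$ is \emph{free} if no special monomial has outer size $2\theta$.
\end{definition}

\begin{proposition}\label{PropTest}
Let $p$ be resonant. For every $\nu$ of the form $q2^h$ or $q(2^i\beta-\frac12)$ with $i\ge0$ there is a test pair of order $\nu$. These pairs can be chosen so that their defects are free and pairwise distinct.
\end{proposition}

\begin{proof}
The $q$-th power of a test pair of order $\nu$ and defect $\theta$ is a test pair of order $q\nu$ and defect $q\theta$. We use \eqref{EqAdd} without further mention.

\medskip\noindent
1. \emph{The order $b-\frac12$ for $b=2^i\beta$ with $i\ge1$.} Let $V=E'\circ f^i$. Since $V$ is pure and symmetric, $L(V)$ is the sum of $\mu[1,b]$ with $\mu\ne0$ and of terms of weight greater than $b$. Define $I$ by $L(I)=\mu x_0Z^{-b}$. Then $V/I$ has the leading form $-\frac12\mu\eps Z^{-b}$. The defect is $2^i\beta$.

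\medskip\noindent
2. \emph{The order $2^h$.} Apply Lemma~\ref{LemmaWindow} to $L(E^\eps)$, that is, with $N=2^h$, $P=0$ and $Q=\frac12\Theta$. By \eqref{EqThetaCoeff} we get
\begin{equation}\label{EqKappaA}
\kappa_1=\tfrac{15}{64}\qquad\text{and}\qquad\kappa_2=-\tfrac{31}{256}\,.
\end{equation}
So $(I,E^\eps/V)$ is a test pair. Its defect is $\alpha$ if $p\ge7$, and $18$ if $p=5$.

\medskip\noindent
3. \emph{The order $\beta-\frac12$.} We first consider, for any $N=2^j\ge16$ and $y=f^j(Z)$, a series
\begin{equation}\label{EqShape}
A+\eps\lambda s^2(\Theta\circ f)/y\qquad\text{with }\lambda\in\BF_p^\times\,.
\end{equation}
Here $\Theta$ is as in Example~\ref{ExPure}. We require that the monomials of $A$ have odd $k$, odd $b>0$ and inner size at least $N$, and that those with $k<0$ have inner size at least $N+2$. The terms of $A$ with $k>0$ can be written as $sP/y$, with $P$ as in Lemma~\ref{LemmaWindow} and odd in $Z$. The series $\Theta\circ f$ is even in $Z$ and equals $Z^{-2}+s^2Z^{-4}+O(Z^{-6})$. So Lemma~\ref{LemmaWindow} applies to \eqref{EqShape}, up to terms of weight at least $N+2$ in the first component, with
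\begin{equation}\label{EqKappaB}
\kappa_1=-\tfrac12(\lambda+P_{0,1})\qquad\text{and}\qquad\kappa_2=\tfrac34\lambda\ne0\,.
\end{equation}
Now take $N=2^{h+1}$ and $A=L(E')$, so that $P_{0,1}\ne0$. Multiply $E'$ by a power of $(E\circ f)^\eps$ for which $\lambda=-P_{0,1}$. Then $\kappa_1=0$, and we obtain a test pair of order $\beta-\frac12$ and defect $N+2=2\alpha$.

\medskip\noindent
If $h'>1$ we use all $q$-th powers of the pairs constructed so far. If $h'=1$, that is $p=2^h-1$, then $p\alpha=2^{2h}-1$ is not free. In this case we use the pairs of steps~2 and 3 only for $q=1$. We modify their $p$-th powers in the next two steps, and use all $q$-th powers of the results. Each modification is by elements of $\CI$ and $\CV$ of larger order, so it does not change the order of the pair.

\medskip\noindent
4. \emph{The order $p2^h$ for $h'=1$.} Let $D$ be the quotient $V/I$ for the pair of step~2, and let $N=2^{2h}=p\alpha+1$. The leading form of $D$ is $\mu\eps Z^{-\alpha}$ with $\mu\ne0$. Hence $L(D^p)\equiv\mu\eps Z^{1-N}$ modulo terms of weight at least $N-1+p/2>N+1$. By \eqref{EqTheta}, division by a power of $T_{2h}^\eps$ turns this into $-\mu\eps s^2\Theta/(2f^{2h}(Z))$. Lemma~\ref{LemmaWindow} and \eqref{EqKappaA} yield a test pair of defect $2^{2h}+1$.

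\medskip\noindent
5. \emph{The order $p(\beta-\frac12)$ for $h'=1$.} Let $D$ be the quotient $V/I$ for the pair of step~3. Since $E'$ is pure and symmetric, the only monomial of $L(E')$ that can have $k<0$ and weight less than $2\alpha+1$ is $[-1,\beta]$. So modulo terms of weight at least $2\alpha+1$ we have
\[
L(D)\equiv\frac{\mu\eps+\mu'u}{f(Z)^\alpha}+\mu''\,[1,2\alpha+1]\qquad\text{with }\mu\ne0\,.
\]
We remove the last term by the element of $\CI$ with Cayley transform $\mu''x_0Z^{-2\alpha-1}$. Put $N=2^{2h+1}=2p\alpha+2$. Then
\[
L(D^p)\equiv\frac{\mu\eps}{f(Z)^{p\alpha}}+\mu's^{2-N}\frac{u^p}{(u^2-1)^{p\alpha}}
\]
modulo terms of weight at least $N-2+p\ge N+5$. By \eqref{EqTheta}, division by a power of $(T_{2h}\circ f)^\eps$ brings the second component into the shape \eqref{EqShape} with $\lambda=-\mu/2$. By Lemma~\ref{LemmaBranch}(b) and Lemma~\ref{LemmaExist}(a) with $j=2h$, the function $u^p/(u^2-1)^{p\alpha}$ lies in $G_{N-2}$. After division by a symmetric unit, the monomials of the first component therefore have odd $k$, odd $b>0$ and inner size at least $N$. Those with $k<0$ and inner size $N$ have $b<N$, and by Lemma~\ref{LemmaExist}(b) a further symmetric unit removes them. We have reached the shape \eqref{EqShape}. By \eqref{EqKappaB} we obtain a test pair of defect $2^{2h+1}+1$ if $\kappa_1\ne0$, and of defect $2(2^{2h}+1)$ if $\kappa_1=0$.

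\medskip\noindent
6. The defects found in steps~1 to 5 are prime to $p$ and pairwise distinct. So the defects of all pairs that we use are distinct. By \eqref{EqSizes}, the odd part of the outer size of a special monomial is $q(2^jb-1)$ with $j\ge1$ and $b\in\{1,\alpha,\beta\}$. If the outer size is divisible by $4$, one can take $b\ne\alpha$. Each of our defects has odd part $q(2^a+1)$ with $a$ as in Lemma~\ref{LemmaDioph}, and with $q=1$ when $a=h$ and $h'=1$. The value $a=h+1$ occurs only in step~1, where the defect is even. So Lemma~\ref{LemmaDioph} shows that all defects are free.
\end{proof}

\begin{theorem}\label{ThmIntegral}
Let $F\in\CI\cap\CV$. Then there are finite products $T$ of integer powers of the $T_l(x_0)$ with $l\ge2$ for which $F/T$ has arbitrarily large order.
\end{theorem}

\begin{proof}
Starting from $(F,F)$ we construct a sequence of pairs $(I,V)\in\CI\times\CV$. Suppose that the order $\nu$ of $I$ is less than the order of $V/I$. Then $I$ and $V$ have the same leading form, and Lemmas~\ref{LemmaLeading} and \ref{LemmaGamma} leave three possibilities.
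\begin{enumerate}
\item The form is a linear combination of monomials $[q,q2^i]$.
\item The prime $p$ is resonant, $\nu=q(2^i\beta-\frac12)$, and the form is a multiple of $[q,q2^i\beta]$.
\item The prime $p$ is resonant, $\nu=q2^h$, and the form comes from $\Gamma_{2\nu}=\BF_p\gamma_{q,\alpha}$.
\end{enumerate}
In case (a) we cancel the leading form by dividing $I$ and $V$ by the same product of powers of the $T_{i+2}(x_0)$. In cases (b) and (c) the possible common leading forms lie on a line, which also contains that of the test pair of order $\nu$ from Proposition~\ref{PropTest}. So we can cancel the leading form by dividing $(I,V)$ by the $a$-th power of this pair, with $0<a<p$. In all cases the order of $I$ increases. If only case (a) ever occurs, then $I=V$ throughout and the theorem follows.

Assume that a test pair is used. Each pair is used at most once, and their defects are distinct. So from then on the order $\theta$ of $V/I$ is the least defect used so far, and the second component of its leading form is $\mu Z^{-\theta}$ with $\mu\ne0$. Since $\theta$ does not increase, we arrive at a pair in which $I$, and hence $V$, has order at least $\theta$. By Lemma~\ref{LemmaLeading}(b) the part of weight $\theta$ of the second component of $L(V)$ is the sum of $\mu Z^{-\theta}$ and the terms with $k\ge0$ of some $s^{-2\theta}r\gamma$. It is non-zero, because for $\gamma\ne0$ it contains a monomial with $k>0$. By Lemma~\ref{LemmaLeading}(a) there is a special monomial of outer size $2\theta$. This is a contradiction, since $\theta$ is free.
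\end{proof}

\begin{corollary}\label{CorApprox}
Let $F$ be a quotient of monic polynomials of the same degree in $\BF_p[c][Z]$ with all zeros in $J$, and assume $F(-Z)=F(Z)^{-1}$. Then for every $N$ there is a finite product $T$ of integer powers of the $T_l$ with $F/T=1+O(Z^{-N})$.
\end{corollary}

\begin{proof}
Let $d(e_0,e_1)$ be the degree of the divisor of $F$ on the cylinder given by $(e_0,e_1)$. The functional equation gives $d(-e_0,e_1)=-d(e_0,e_1)$, and invariance under $s\mapsto-s$ gives $d(-e_0,-e_1)=d(e_0,e_1)$. For $T_1$ we have $d(1,1)=-1$. After multiplying $F$ by a power of $T_1$ we may therefore assume that all four degrees vanish. Now apply Lemma~\ref{LemmaGlobal} and Theorem~\ref{ThmIntegral}.
\end{proof}

\section{Irreducibility}\label{SectIrred}

\begin{proposition}\label{PropDivisor}
Let $F$ be as in Corollary~\ref{CorApprox}, with divisor supported on $J_{m,n}$ for some $m,n\ge1$. Then there are integers $a_l$ with $\ord_\xi F\equiv\sum_{l\mid n}a_l\ord_\xi T_l\bmod p$ for all $\xi\in J$.
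\end{proposition}

\begin{proof}
For $U\in\CU_0$ and $S\in\BF_2[t]$ set $\langle U,S\rangle:=\sum_\xi\ord_\xi(U)\chi_S(\xi)\in\BF_p$. If $S(0)=0$, this vanishes for $F$ and for all $T_l$ by the functional equation. The poles of $T_l$ are the points of $J_{0,l}$, and its zeros are their negatives. So $\langle T_l,S\rangle=0$ unless $t^l+1$ divides $S$.

We claim that every class $S_0$ modulo $t^m(t^n+1)$ with $S_0(0)=1$ has a representative $S$ which is not divisible by any $t^l+1$ with $l\nmid n$. It suffices to consider, for each prime $\ell$, the least power $l$ of $\ell$ which does not divide $n$. Take $S=S_0+t^m(t^n+1)H$, where $H$ runs through the polynomials of degree less than $d$. Divisibility by $t^l+1$ determines $H$ modulo $(t^l+1)/(t^{l/\ell}+1)$. So it holds for a proportion at most $2^{1-\ell}+2^{-d}$ of all $H$. As $S\ne0$, only the primes $\ell\le d+O(1)$ matter. Since $\sum_\ell2^{1-\ell}<\frac56$, the claim follows by taking $d$ large.

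Fix such representatives $S$, and apply Corollary~\ref{CorApprox} with $N\ge2^{1+\deg S}$ for all of them. Let $T=\prod_lT_l^{a_l}$. The logarithmic derivative of $F/T$ is $O(Z^{-N-1})$. This means that $\sum_\xi\ord_\xi(F/T)\,G(\xi)=0$ for every $G\in K[Z]$ of degree less than $N$. For $S=\sum_{i\in I}t^i$ take $G=\prod_{i\in I}(f^i(Z)/s)$ and reduce modulo $1/s$. We get $\langle F/T,S\rangle=0$. By the choice of $S$, the same holds for $F/\prod_{l\mid n}T_l^{a_l}$. The divisor of this function is supported on $J_{m,n}$ and is orthogonal to all $\chi_S$. So it vanishes modulo $p$.
\end{proof}

\begin{theorem}\label{ThmMain}
Let $p\ge5$ be a prime. Then $\Phi_{m,n}$ is irreducible in $\overline\BF_p[c,Z]$ for all $m\ge0$ and $n\ge1$.
\end{theorem}

\begin{proof}
Let $P$ be a factor of $\Phi_{m,n}$, which we may take monic in $Z$. Its zeros are simple and lie in $J\subset K$. So its coefficients lie in $\overline\BF_p[c]\cap K=\BF_p[c]$. We apply Proposition~\ref{PropDivisor} to $F=(-1)^{\deg P}P(Z)/P(-Z)$, whose divisor is supported on $J_{\max\{m,1\},n}$.

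Let $m=0$ and let $\xi$ have exact period $n$. Then $-\xi$ is not periodic. Hence $\ord_\xi P=\ord_\xi F\equiv-a_n\bmod p$. The right side is independent of $\xi$ and the left side is $0$ or $1$. So $P=1$ or $P=\Phi_{0,n}$. The case $m=1$ follows, because $\Phi_{1,n}(Z)=\pm\Phi_{0,n}(-Z)$.

Let $m\ge2$. No $T_l$ has a zero or a pole at a point of exact preperiod $m$. Therefore $\ord_\xi P=\ord_{-\xi}P$ for all $\xi$. It follows that $P=P_1\circ f$ for a factor $P_1$ of $\Phi_{m-1,n}$, and we conclude by induction on $m$.
\end{proof}

\begin{corollary}
Over every field of characteristic $p\ge5$ the curves $Y_1(n)$, $Y_0(n)$ and $Y_1(m,n)$ are geometrically irreducible. \qed
\end{corollary}

\begin{remark}\label{RemThree}
For $p=3$ there are two resonances, $(h,h')=(2,1)$ and $(6,3)$. For the first one Proposition~\ref{PropDioph} is false, since $2\alpha-1=3^2(2-1)$. In addition, the coefficients $\frac{15}{64}$ in \eqref{EqKappaA} and $\frac34\lambda$ in \eqref{EqKappaB} vanish. We make no assertion in characteristic $3$.
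\end{remark}

\begin{thebibliography}{DKOPRW19}

\bibitem[Bou92]{Bousch}
T.~Bousch: \emph{Sur quelques probl\`emes de dynamique holomorphe}, Ph.D.\ thesis, Universit\'e de Paris-Sud, Orsay, 1992.

\bibitem[BT14]{BuffTan}
X.~Buff, Tan Lei: \emph{The quadratic dynatomic curves are smooth and irreducible}, in: Frontiers in Complex Dynamics, Princeton University Press, 2014.

\bibitem[BMR00]{BMR}
Y.~Bugeaud, M.~Mignotte, Y.~Roy: \emph{On the Diophantine equation $(x^n-1)/(x-1)=y^q$}, Pacific J.\ Math.\ {\bfseries 193} (2000), 257--268.

\bibitem[DKOPRW19]{DKOPRW}
J.~R.~Doyle, H.~Krieger, A.~Obus, R.~Pries, S.~Rubinstein-Salzedo, L.~West: \emph{Reduction of dynatomic curves}, Ergodic Theory Dynam.\ Systems {\bfseries 39} (2019), 2717--2768; arXiv:1703.04172.

\bibitem[DP20]{DP}
J.~R.~Doyle, B.~Poonen: \emph{Gonality of dynatomic curves and strong uniform boundedness of preperiodic points}, Compos.\ Math.\ {\bfseries 156} (2020), 733--743; arXiv:1711.04233.

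\bibitem[FP04]{FvdP}
J.~Fresnel, M.~van der Put: \emph{Rigid analytic geometry and its applications}, Progress in Mathematics {\bfseries 218}, Birkh\"auser, 2004.

\bibitem[Gao16]{Gao}
Y.~Gao: \emph{Preperiodic dynatomic curves for $z\mapsto z^d+c$}, Fund.\ Math.\ {\bfseries 233} (2016), 37--69.

\bibitem[LS94]{LS}
E.~Lau, D.~Schleicher: \emph{Internal addresses in the Mandelbrot set and irreducibility of polynomials}, Stony Brook preprint 1994/19.

\bibitem[Mor96]{Morton}
P.~Morton: \emph{On certain algebraic curves related to polynomial maps}, Compositio Math.\ {\bfseries 103} (1996), 319--350.

\bibitem[Smy71]{Smyth}
C.~J.~Smyth: \emph{On the product of the conjugates outside the unit circle of an algebraic integer}, Bull.\ London Math.\ Soc.\ {\bfseries 3} (1971), 169--175.

\bibitem[Zsi92]{Zsig}
K.~Zsigmondy: \emph{Zur Theorie der Potenzreste}, Monatsh.\ Math.\ Phys.\ {\bfseries 3} (1892), 265--284.

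\end{thebibliography}

\end{document}
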